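\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\epsilon}
\newcommand{\bdy}{\partial}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Ubiquitous quasi-Fuchsian surfaces of optimal genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
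\subjclass[2020]{57K32, 30F40, 20H10}

\begin{abstract}
Cooper and Futer proved that closed quasi-Fuchsian surfaces are ubiquitous in every finite volume hyperbolic $3$--manifold, and Kahn and Wright showed that the surfaces can be taken nearly Fuchsian. We determine how much genus ubiquity requires. A single closed, nearly Fuchsian surface of genus $O(\delta^{-3})$ has elevations separating every pair of planes at distance at least $\delta$ over a given compact set, and no collection of smaller total genus does this, up to a constant factor. In a closed manifold, the surface can be taken $(1+\delta)$--quasi-Fuchsian. The main step approximates translations of the frame bundle by permutations of a finite set, and then solves the surface relation exactly.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\HH^3/\Gamma$ be a complete, orientable hyperbolic $3$--manifold of finite volume, let $M_0\subset M$ be compact, and let $0<\delta\le 1$. Consider pairs of planes $\Pi,\Pi'\subset\HH^3$ with $d(\Pi,\Pi')\ge\delta$ whose common perpendicular meets the preimage of $M_0$. We call a collection of immersed surfaces in $M$ \emph{$\delta$--ubiquitous over $M_0$} if every such pair is separated by an elevation to $\HH^3$ of one of the surfaces. Our main result is as follows.

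\begin{theorem}\label{Thm:Main}
Let $M$ be a finite volume hyperbolic $3$--manifold, let $M_0\subset M$ be compact, and let $K>1$. There is a constant $C$ such that for every $\delta\in(0,1]$, the manifold $M$ contains a closed, connected, immersed $K$--quasi-Fuchsian surface of genus at most $C\delta^{-3}$ that is by itself $\delta$--ubiquitous over $M_0$.
\end{theorem}

Quasi-Fuchsian (QF) surfaces are reviewed in Section~\ref{Sec:QF}. The exponent $3$ is optimal for every $M$, even if one allows many surfaces and gives up all control of $K$.

\begin{theorem}\label{Thm:Lower}
There is an absolute constant $c>0$ such that every collection of closed QF surfaces that is $\delta$--ubiquitous over $M_0$ has total genus at least $c\vol(M_0)\,\delta^{-3}$.
\end{theorem}

Cooper and Futer \cite[Theorem 1.1]{CF} proved that the collection of all closed QF surfaces in $M$ is \emph{ubiquitous}, which means $\delta$--ubiquitous over $M_0$ for all $\delta$ and $M_0$. For closed $M$ this is due to Kahn and Markovic \cite{KM}. For cusped $M$, closed QF surfaces had earlier been found by Masters and Zhang \cite{MZ} and by Baker and Cooper \cite{BC}. Kahn and Wright \cite[Theorem 1.1]{KW} proved that the $K$--QF surfaces are ubiquitous for each $K>1$. Theorem~\ref{Thm:Main} contains these statements, none of which bounds the genus.

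Later work has addressed the geometry of the surfaces \cite{Rao}, their number \cite{HRW}, and their asymptotic density \cite{AL, Han}. The closest quantitative result that we know is two-dimensional. Luo \cite{Luo} showed that two closed hyperbolic surfaces have covers of degree at most $\eps^{-k}$ within Teichm\"uller distance $\eps$, where $k$ depends on the surfaces. In constructions from good pants, the size of the output depends on the rate of mixing. The construction that produces our exponent uses neither pants nor mixing. For closed manifolds it is independent of \cite{KM, KW}, and it proves more.

\begin{theorem}\label{Thm:Closed}
Let $M$ be a closed hyperbolic $3$--manifold. For every $\delta\in(0,1]$, there is a closed, connected, immersed $(1+\delta)$--QF surface of genus at most $C\vol(M)\,\delta^{-3}$ that is $\delta$--ubiquitous over $M$. The constant $C$ depends only on a lower bound for the injectivity radius of $M$.
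\end{theorem}

When $M$ has cusps, our construction leaves a small amount of boundary, which we close up using pieces of Kahn--Wright surfaces. This is why $K$ is fixed in Theorem~\ref{Thm:Main}. We do not know whether one can take $K=1+\delta$ in the cusped case while keeping the genus $O(\delta^{-3})$.

\subsection{Proof outline and organization}
The frame bundle $X$ of $M$ is foliated by orbits of $\SL_2(\RR)$, which correspond to planes and have codimension $3$. In Section~\ref{Sec:Background}, we stretch the transverse directions by a factor $1/\eps$, where $\eps$ is comparable to $\delta$. Then $X$ has volume of order $\eps^{-3}$. Our goal is an action of a fixed Fuchsian surface group on a set of this size, which is coarsely dense in $X$ and on which the generators act almost as they do on $X$. Such an action defines the required surface.

In Section~\ref{Sec:Models}, we approximate translations of $X$ by permutations of a net. A homological argument ensures that every relation holds up to a fixed number of short-range involutions. In Section~\ref{Sec:Relation}, we remove these involutions. We run many quasi-Fuchsian deformations of the surface group at once, all conjugate to one another on certain handles. Sheets that agree along a handle can be permuted there, and there are enough such permutations to produce any of the involutions.

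Section~\ref{Sec:Surfaces} converts the action into a surface and proves Theorem~\ref{Thm:Closed}. If $M$ has cusps, the construction fails on a set of volume about $\eps^{-1}$. This is so much smaller than $\eps^{-3}$ that we can afford a wasteful repair, which is carried out in Section~\ref{Sec:Cusps}. Finally, Section~\ref{Sec:Lower} proves Theorem~\ref{Thm:Lower}.

\section{Background}\label{Sec:Background}

This section fixes notation and gives a criterion for $\delta$--ubiquity.

\subsection{Quasi-Fuchsian surfaces}\label{Sec:QF}
A closed surface subgroup of $\Gamma$ is \emph{$K$--QF} if a $K$--quasiconformal map conjugates it to a Fuchsian group. We represent it by a surface in the convex core of the corresponding cover, so that each elevation lies in the convex hull of its limit set. An elevation then separates $\Pi$ from $\Pi'$ as soon as its limit set is an essential curve in the open annulus between $\bdy\Pi$ and $\bdy\Pi'$. Conversely, separation forces the limit set to be essential in the closed annulus.

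We use the following standard facts \cite{Epstein, Leininger}. Suppose that a complete surface immersed in $\HH^3$ has principal curvatures at most $\kappa$ in absolute value, where $\kappa$ is small. Then it is a $(1+O(\kappa))$--bilipschitz embedded plane, and its geodesics are $O(\kappa)$--close to geodesics of $\HH^3$ in position and direction. A surface group that preserves it and acts cocompactly is $(1+O(\kappa))$--QF.

\subsection{A stretched metric on the frame bundle}
Let $G=\SL_2(\CC)$ and $H=\SL_2(\RR)$. Let $\HH^2\subset\HH^3$ be the plane preserved by $H$, and let $o\in\HH^2$ be the point fixed by $\mathrm{SU}(2)$. We also write $\Gamma$ for its preimage in $G$, so that $X=\Gamma\backslash G$ is the frame bundle of $M$. Put $h_t=\diag(e^{t/2},e^{-t/2})$ and $m_\theta=\diag(e^{i\theta/2},e^{-i\theta/2})$.

For $0<\eps\le1$, give $\mathfrak g=\mathfrak h\oplus i\mathfrak h$ the norm
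\[
\|\xi+i\zeta\|_\eps^2=\|\xi\|^2+\eps^{-2}\|\zeta\|^2,
\]
where $\|\cdot\|$ is the Frobenius norm. This defines a left-invariant metric $d_\eps$ on $G$, which descends to $X$. Write $|g|_\eps=d_\eps(1,g)$. The volume $\vol_\eps(X)$ is a constant multiple of $\eps^{-3}\vol(M)$.

In an orthonormal basis, the structure constants of $\mathfrak g$ are bounded independently of $\eps$. Hence the metric and the group operations are uniformly smooth in exponential coordinates, and right translation by $g$ is $e^{O(|g|_\eps)}$--bilipschitz. Define
\[
X_r=\{\Gamma x: d_\eps(x,\gamma x)<r\text{ for some }\gamma\in\Gamma\smallsetminus\{1\}\}.
\]
Then $X_rg\subset X_{r'}$, where $r'=e^{O(|g|_\eps)}r$. If $M$ is closed and $r$ is small compared to its injectivity radius, then $X_r$ is empty for all $\eps$.

If $M$ has cusps, fix a $\Gamma$--invariant family of closed horoballs, one at each parabolic point. We take them disjoint from the preimage of the $2$--neighborhood of $M_0$, and at distance at least $10D_0$ from one another, where $D_0$ is a large absolute constant. The \emph{height} of a point is its depth in these horoballs, and is zero outside them.

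\begin{lemma}\label{Lem:Thin}
Suppose that $M$ has cusps and $r$ is small in terms of $M$. Then $\vol_\eps(X_r)=O(\eps^{-1}\log^2(2/\eps))$, and frames outside $X_r$ have height at most $\log(1/\eps)+O(1)$. The constants depend on $M$, $r$ and the horoballs.
\end{lemma}

\begin{proof}
Since $d_\eps\ge d_1$, only parabolic elements contribute to $X_r$. Put a cusp at $\infty$ and write $x=nh_{\log t}k$, with $n$ a translation and $k\in\mathrm{SU}(2)$. Haar measure is $t^{-3}\,dn\,dt\,dk$. If $\gamma$ is translation by $z$, then $x^{-1}\gamma x=\exp(t^{-1}\Ad(k^{-1})zE)$, where $E$ is the elementary nilpotent matrix. Taking a shortest $z$ shows that $\Gamma x\in X_r$ once $t$ is a large multiple of $1/\eps$.

In general, $d_\eps(x,\gamma x)<r$ requires that $|z|=O(t)$, and that $\Ad(k^{-1})zE/|z|$ have imaginary part $O(s)$, where $s=\eps t/|z|$. Up to sign, the entries of this matrix are $a^2,ab,b^2$, where $(a,b)$ is uniformly distributed on $S^3$ as $k$ varies. If $|a|\ge|b|$, the condition puts $\arg a$ within $O(s)$ of a multiple of $\pi/2$, and $b$ within $O(s)$ of a line. So it has probability $O(s^2)$. Summing over $z$, we bound the Haar measure of $X_r$ by a constant times
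\[
\int_1^\infty\min\{1,\ \eps^2t^2\log 2t\}\,t^{-3}\,dt=O(\eps^2\log^2(2/\eps)).\qedhere
\]
\end{proof}

\subsection{Framed surfaces}
For $y=ko\in\HH^2$ with $k\in H$, put $|g|_{\eps,y}=|k^{-1}gk|_\eps$. This does not depend on the choice of $k$, and
\begin{equation}\label{Eq:Move}
|g|_{\eps,y}\le e^{d(y,y')}|g|_{\eps,y'}.
\end{equation}
In discussing framings we work modulo $\pm1$. A \emph{convex surface} is a finite disjoint union of quotients $\widetilde N/\Delta$, where $\Delta$ is a torsion-free Fuchsian group and $\widetilde N\subset\HH^2$ is closed, convex and $\Delta$--invariant.

\begin{definition}
An \emph{$(\eta,\eps)$--framing} of $\widetilde N/\Delta$ is a homomorphism $\rho\colon\Delta\to\Gamma$ together with a Borel map $\phi\colon\widetilde N\to G$, such that $\phi(\lambda y)=\rho(\lambda)\phi(y)\lambda^{-1}$ for $\lambda\in\Delta$, and
\[
|\phi(y)^{-1}\phi(y')|_{\eps,y}\le\eta\qquad\text{whenever } d(y,y')\le1.
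\]
An \emph{$\eta$--framing} is an $(\eta,1)$--framing. The \emph{height} of $y$ is that of $\phi(y)y\in\HH^3$.
\end{definition}

Every $(\eta,\eps)$--framing is an $\eta$--framing. We always assume that $\eta$ is below a small absolute constant.

\begin{lemma}\label{Lem:Smooth}
Let $(\rho,\phi)$ be an $\eta$--framing of $\widetilde N/\Delta$.
\begin{enumerate}
\item If it is an $(\eta,\eps)$--framing, then it extends to an $(O(\eta),\eps)$--framing of $\HH^2/\Delta$.
\item If $\widetilde N=\HH^2$, there is a smooth, $\rho$--equivariant, $1.01$--bilipschitz embedding $f\colon\HH^2\to\HH^3$ with principal curvatures $O(\eta)$, and with $f(y)$ within $O(\eta)$ of $\phi(y)y$. If $\phi$ is an $(\eta,\eps)$--framing on the ball $B(y,2)$, then the principal curvatures at $y$ are $O(\eta\eps)$, and the tangent plane at $f(y)$ is $O(\eta\eps)$--close to $\phi(y)\HH^2$.
\end{enumerate}
\end{lemma}

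\begin{proof}
Let $\pi\colon\HH^2\to\widetilde N$ be the nearest point projection. Fix a smooth radial bump function $\chi$ of radius $1/2$. For $y\in\widetilde N$, let $\bar\phi(y)$ be the solution near $\phi(y)$ of
\[
\int\chi(d(y,y'))\,\log\big(\bar\phi(y)^{-1}\phi(\pi y')\big)\,dy'=0 .
\]
Then $\bar\phi$ is equivariant. Normalize so that a given point is $o$ and $\phi(o)=1$. By the implicit function theorem and the uniform smoothness of the group law, $\bar\phi=\exp(\xi+i\zeta)$ near $o$, where $\xi=O(\eta)$ and $\zeta=O(\eta\eps)$ in the $C^2$ norm.

For (1), use $\bar\phi\circ\pi$ outside $\widetilde N$. At distance $t$ from $\widetilde N$, the map $\pi$ contracts by $O(e^{-t})$, which cancels the loss in \eqref{Eq:Move}.

For (2), put $f(y)=\bar\phi(y)y$. Near $o$, the map $y\mapsto\exp(\xi(y))y$ takes values in $\HH^2$ and is $O(\eta)$--close to the identity in $C^2$. The map $f$ is $O(\eta\eps)$--close to it in $C^2$. The local assertions follow, and the global ones follow from Section~\ref{Sec:QF}.
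\end{proof}

From now on, set $w=1.1\log(1/\eps)$.

\begin{lemma}\label{Lem:Criterion}
There is an absolute constant $c_0>0$ such that the following holds whenever $\eps\le c_0\delta$. Let $S$ be a closed surface with an $\eta$--framing. Suppose that every frame over the $1$--neighborhood of $M_0$ is within $d_\eps$--distance $\eta$ of a frame $\Gamma\phi(ko)k$, where $k\in H$ and $\phi$ is an $(\eta,\eps)$--framing on $B(ko,w+2)$. Then $S$ is $\delta$--ubiquitous over $M_0$.
\end{lemma}

\begin{proof}
Given $\Pi$ and $\Pi'$, choose a subsegment of length $\delta$ of their common perpendicular that meets the preimage of $M_0$. Choose $x\in G$ so that $xo$ is its midpoint and $x\HH^2$ is its perpendicular bisector. After translating by $\Gamma$, we have $d_\eps(x,\phi(ko)k)\le\eta$. So the tangent plane of $f$ at $ko$ is $O(\eps)$--close to $x\HH^2$.

Follow a unit speed geodesic of the surface $f(\HH^2)$ starting at $f(ko)$. Its curvature $\kappa(t)$ in $\HH^3$ is $O(\eps)$ for $t\le0.99w$, and is $O(\eta)$ for all $t$. Seen from $f(ko)$, the ideal endpoint of its tangent ray moves with speed $O(\kappa(t)e^{-0.99t})$. The total motion is therefore $O(\eps+e^{-0.98w})=O(\eps)$. Thus, seen from $xo$, the limit set is $O(\eps)$--close to $x\,\bdy\HH^2$ as a parametrized circle. The annulus between $\bdy\Pi$ and $\bdy\Pi'$ contains the $\delta/3$--neighborhood of this circle.
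\end{proof}

\section{Permutations that model translations}\label{Sec:Models}

In this section, we replace $X$ by a finite set $Z$, and right translations by permutations of $Z$. All permutations act on the right.

\subsection{Conventions}
Throughout Sections~\ref{Sec:Models} and~\ref{Sec:Relation}, we fix $r_0\in(0,1)$ and a small $\sigma>0$, and measure distances in $G$ and $X$ by $d=d_\eps/\sigma$. A quantity is \emph{bounded} if it has a bound independent of $M,\eps,r_0,\sigma$. This bound may depend on the bounds in the hypotheses, including an upper bound on $|g|_\eps$ for the elements $g$ involved. The scale $\sigma$ is chosen last, in terms of $r_0$ and the finitely many bounds that occur. We may thus assume that balls of bounded radius in $G$ are $2$--bilipschitz to Euclidean balls, and that they embed in $X$ when centered outside $X_{r_0}$. Every ball of bounded radius in $X$ contains boundedly many $1$--separated points.

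A point is \emph{thin} if it lies in $X_{Cr_0}$, where $C$ is bounded and may grow from one statement to the next. With this convention, translates of thin points are thin, and so are points at bounded distance from thin points. When $M$ is closed, there will be no thin points at all.

A \emph{$k$--chain} is a signed Radon measure on $X^{k+1}$ supported on tuples of bounded diameter. The bound is its \emph{range}. The boundary $\bdy$ is the alternating sum of the face maps, and $G$ acts on chains by right translation. A chain is \emph{integral} if it is a locally finite integer combination of tuples. It is \emph{bounded} if its total variation over the tuples starting in any unit ball is bounded. Write $c\equiv c'$ if $c-c'$ is the sum of an integral chain and a boundary. No bound on mass is implied by this notation.

Fix a maximal $1$--separated set $V\subset X$ and a Borel nearest point map $P\colon X\to V$. Let $\mu$ be a bounded multiple of the volume of $d$, chosen so that $\mu(X)$ is an integer and $\mu(P^{-1}v)\ge1$ for all $v\in V\smallsetminus X_{r_0}$.

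\subsection{Rounding the Haar measure}

\begin{lemma}\label{Lem:Cells}
There is a partition of $X$ into cells of mass $1$, indexed by a finite set $Z$, and a position in $V$ for each $z\in Z$, with the following properties.
\begin{enumerate}
\item Each $v\in V$ is the position of boundedly many points, and of at least one if $v\notin X_{r_0}$.
\item The cell of $z$ lies within bounded distance of $z$, or else both lie in $X_{2r_0}$.
\item Regarding $Z$ as a $0$--chain, we have $Z-\mu=\bdy\tau$ for a bounded $1$--chain $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a rooted spanning tree on $V$ with edges of length at most $3$, and work toward the root. Each vertex $v$ holds $P^{-1}v$, together with whatever its children pass to it. It forms as many cells as possible, with position $v$, and passes the remainder, of mass $m_v<1$, to its parent $v'$. If $v\notin X_{r_0}$, we take this remainder inside $P^{-1}v$. All but finitely many subtrees have mass less than $1$ and pass on everything, so the process is well defined. Nothing remains at the root. Now (1) and (2) are clear, and (3) holds with $\tau=\int(x,Px)\,d\mu+\sum m_v\,(v,v')$.
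\end{proof}

The next lemma is an elementary relative of the deformation theorem of Federer and Fleming \cite{FF}.

\begin{lemma}\label{Lem:Round}
Suppose that $c$ is a bounded chain and $c-\bdy b$ is integral. Then there is a bounded chain $b'\equiv b$. In particular, $c-\bdy b'$ is bounded and integral. The bounds depend only on the bound for $c$ and the range of $b$.
\end{lemma}

\begin{proof}
The prism operator $Q(x_0,\dots,x_k)=\sum(-1)^i(Px_0,\dots,Px_i,x_i,\dots,x_k)$ satisfies $1-P=\bdy Q+Q\bdy$. It preserves boundedness and integrality. Hence $b\equiv Pb+Qc$. Replace each coefficient of $Pb$ by its fractional part.
\end{proof}

Let $\alpha$ be a finite integer combination of small tuples in $G$. For a chain $c$ in $X$, let $c\times\alpha$ be the image of their shuffle product under the action $X\times G\to X$. If $c$ has degree $k$, then
\[
\bdy(c\times\alpha)=\bdy c\times\alpha+(-1)^kc\times\bdy\alpha,\qquad (c\times\alpha)g=c\times(\alpha g).
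\]
Because $\mu$ is invariant, $\mu\times\alpha$ depends only on $\alpha$ modulo left translation of the individual tuples.

\begin{lemma}\label{Lem:Haar}
Let $\alpha$ be a $2$--chain in $G$ of range at most $1$, whose boundary vanishes modulo left translation. Then $\mu\times\alpha$ is a boundary.
\end{lemma}

\begin{proof}
Regard small tuples as singular simplices by geodesic coning. Choose a smooth partition of unity $\{\psi_v\}$, with $\psi_v$ supported in $B(v,2)$. For a tuple $\mathbf v=(v_0,\dots,v_k)$ in $V$, put $\omega_{\mathbf v}=\psi_{v_0}d\psi_{v_1}\wedge\dots\wedge d\psi_{v_k}$. By Stokes' theorem and $\sum\psi_v=1$, the Whitney map $s\mapsto\sum_{\mathbf v}(\int_s\omega_{\mathbf v})\,\mathbf v$ is a chain map. It is chain homotopic, with bounded range, to the map applying $P$ to the vertices of $s$: construct the homotopy inductively, by coning from the image of the first vertex. Integrating over $X$, we find that the cycle $\mu\times\alpha$ is homologous to
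\begin{equation}\label{Eq:Whitney}
\sum_{\mathbf v\in V^3}\Big(\int_\alpha\bar\omega_{\mathbf v}\Big)\mathbf v .
\end{equation}
Here $\bar\omega$ is the integral over $x\in X$ of the pullback of $\omega$ under $g\mapsto xg$. It is a left-invariant form on $G$, and $\overline{d\omega}=d\bar\omega$.

By hypothesis, integration over $\alpha$ kills the differentials of left-invariant $1$--forms. Whitehead's lemma gives $H^2(\mathfrak g;\RR)=0$, so it kills all closed left-invariant $2$--forms. Hence $\int_\alpha\bar\omega=\Phi(d\bar\omega)$ for some linear functional $\Phi$ on left-invariant $3$--forms. Using $\sum\psi_v=1$ again, we see that \eqref{Eq:Whitney} is the boundary of $\sum_{\mathbf v\in V^4}\Phi(\bar\omega_{\mathbf v})\,\mathbf v$.
\end{proof}

From here on, all elements of $G$ are taken in one compact set, large enough to contain those used in Section~\ref{Sec:Relation}. No bounds depend on this set.

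\begin{proposition}\label{Prop:Cocycle}
There are bounded integral $1$--chains $n_g$ with $\bdy n_g=Z-Zg$, such that $n_h+n_gh-n_{gh}$ is always the boundary of a bounded integral chain.
\end{proposition}

\begin{proof}
We first find $2$--chains $A_g$, of bounded range but arbitrary mass, such that
\begin{equation}\label{Eq:Cocycle}
\tau-\tau g-\bdy A_g\ \text{ is integral},\qquad A_h+A_gh-A_{gh}\equiv0 .
\end{equation}
If $\tau$ is changed by $\bdy b$, we can change $A_g$ by $b-bg$. So in proving \eqref{Eq:Cocycle} we may subdivide $\tau$ as finely as we like. We take $\tau$, and the chains in $G$ chosen below, so fine that all the products have range at most $1$.

Choose a $1$--chain $\alpha_g$ in $G$ with boundary $(g)-(1)$. Modulo left translation, $\bdy(1,a,ab)=(1,a)+(1,b)-(1,ab)$. Since $\mathfrak g$ is perfect, every small element of $G$ is a product of commutators of small elements. Hence $\alpha_g=\bdy\beta_g$ modulo left translation, for some $2$--chain $\beta_g$. Put
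\[
A_g=\tau\times\alpha_g+\mu\times\beta_g .
\]
Then $\bdy A_g=\tau-\tau g+Z\times\alpha_g$, which gives the first part of \eqref{Eq:Cocycle}.

Since $G$ is simply connected, $\alpha_h+\alpha_gh-\alpha_{gh}=\bdy\Theta$ for a $2$--chain $\Theta$, which we may take in a fixed compact set. We have $\bdy(\tau\times\Theta)=Z\times\Theta-\mu\times\Theta-\tau\times\bdy\Theta$, so
\[
A_h+A_gh-A_{gh}\equiv\mu\times(\beta_h+\beta_gh-\beta_{gh}-\Theta).
\]
The right side is a boundary by Lemma~\ref{Lem:Haar}. This proves \eqref{Eq:Cocycle}.

Return to the original bounded chain $\tau$. Lemma~\ref{Lem:Round} gives a bounded chain $B_g\equiv A_g$, and we put $n_g=\tau-\tau g-\bdy B_g$. Then
\[
n_h+n_gh-n_{gh}=-\bdy(B_h+B_gh-B_{gh}).
\]
The chain in parentheses is bounded and $\equiv0$. By Lemma~\ref{Lem:Round}, it is a bounded integral chain plus a boundary.
\end{proof}

\subsection{Models}
For integral $1$--chains, write $c\sim c'$ if $c-c'$ agrees with the boundary of a bounded integral chain after pairs of thin points are discarded. For $z\in Z$, we write $zg$ for the translate of the position of $z$.

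\begin{definition}
A permutation $u$ of $Z$ is a \emph{model} of $g\in G$ if $d(zg,zu)$ is bounded unless $z$ and $zu$ are both thin, and $\sum_z(zg,zu)\sim n_g$.
\end{definition}

Proposition~\ref{Prop:Cocycle} gives $n_1\sim0$. Since $(x,y)+(y,x)\sim0$, every involution of bounded displacement is a model of $1$.

\begin{proposition}\label{Prop:Models}
Every $g$ has a model, which may be taken to be a single cycle. If $u$ and $v$ are models of $g$ and $h$, then $uv$ and $u^{-1}$ are models of $gh$ and $g^{-1}$.
\end{proposition}

\begin{proof}
For the second assertion, Proposition~\ref{Prop:Cocycle} gives
\[
\sum(zgh,zuv)\sim\sum(zg,zu)h+\sum(zuh,zuv)\sim n_gh+n_h\sim n_{gh},
\]
and likewise $\sum(zg^{-1},zu^{-1})=\sum(zu,zg)g^{-1}\sim-n_gg^{-1}\sim n_{g^{-1}}$.

For the first, consider the matrix whose $(z,z')$ entry is the mass of the part of the cell of $z$ that $g$ carries into the cell of $z'$. It is doubly stochastic, so its support contains a permutation $u_0$. By Lemma~\ref{Lem:Cells}, $d(zg,zu_0)$ is bounded unless both points are thin.

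Off the thin set, $n_g-\sum(zg,zu_0)$ is a bounded integral cycle. Apply $P$ and reverse the edges with negative coefficients, which does not change its $\sim$ class. After adding loops, we obtain a directed multigraph on $V$ whose in-degrees and out-degrees are at most some bounded $m$, with equality at every vertex that is not thin. By K\"onig's edge coloring theorem, it is a union of $m$ partial injections, each defined and onto off the thin set. Let them act on one chosen point of $Z$ at each occupied vertex, and extend them to permutations $v_1,\dots,v_m$ by matching the leftover thin points arbitrarily. Then
\[
\sum_z(zg,zu_0v_1\cdots v_m)\sim\sum_z(zg,zu_0)+\sum_j\sum_z(z,zv_j)\sim n_g ,
\]
so $u=u_0v_1\cdots v_m$ is a model of $g$.

Finally, join two points of $Z$ if they are within distance $3$ or are both thin. This graph is connected. Choose edges forming a spanning tree on the set of cycles of $u$. Multiplying $u$ by the corresponding transpositions, in any order, gives a single cycle. We order them to form one permutation of thin points and boundedly many involutions of displacement at most $3$. The result is still a model of $g$.
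\end{proof}

In the next two lemmas, it is essential that $N_0$ and $A$ are absolute. The second half of the following proof is the light cone argument familiar from the theory of quantum cellular automata; compare \cite{FH}.

\begin{lemma}\label{Lem:Involutions}
There is an absolute constant $N_0$ with the following property. Let $v$ be a model of $1$. For some $D$ depending only on the bounds for $v$, the permutation $v\times\mathrm{id}$ of $Z\times\{1,\dots,D\}$ agrees off the thin set with a product of $N_0$ involutions of bounded displacement.
\end{lemma}

\begin{proof}
All identities in this proof hold off the thin set. Call a permutation \emph{local} if its orbits have bounded diameter. The chain $\sum(z,zv)$ is the boundary of a bounded integral chain on $V$. Moreover,
\[
\bdy(a,b,c)=\big[(a,b)+(b,c)+(c,a)\big]-\big[(a,c)+(c,a)\big].
\]
So $\sum(z,zv)+c_1=c_2$, where each $c_j$ is a bounded sum of directed cycles of length $2$ or $3$. For large bounded $D$, we can realize the cycles of $c_j$ on disjoint subsets of $Z\times\{2,\dots,D\}$. This gives local permutations $\kappa_1,\kappa_2$.

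Let $v'$ act as $v$ on $Z\times\{1\}$ and trivially elsewhere. For all $a,b\in V$, the permutations $v'\kappa_1$ and $\kappa_2$ carry the same number of points from position $a$ to position $b$. Hence $v'\kappa_1=\alpha\kappa_2\beta$, where $\alpha$ and $\beta$ preserve positions. Thus $v'$ is a product of four local permutations, and $v\times\mathrm{id}$ is a product of $4D$ of them. Call these factors \emph{layers}, call their cycles \emph{gates}, and let $R$ bound the diameters of the gates.

Put $R'=20DR$. By coloring a maximal $R'$--separated set, we cover $X$ by an absolute number $N_1$ of families of balls of radius $R'$, where balls in one family are more than $R'$ apart. Take all gates meeting a ball of the first family. Whenever a gate has been taken, also take every gate in an earlier layer that overlaps it. The gates taken can be commuted to the front of the product. They lie within $4DR$ of the first family, so their product is local. Repeat with the remaining gates and the next family. We obtain $N_1$ local factors. Each is a product of two involutions preserving its orbits, so we may take $N_0=2N_1$.
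\end{proof}

\begin{lemma}\label{Lem:Noise}
There is an absolute constant $A$ with the following property. For every large $L$, and $\sigma$ small in terms of $L$ and $r_0$, there is a family $\Ucal_L$ of $O(L^6)$ pairs $(g,u)$, where $d(1,g)\le L$ and $u$ is a model of $g$ with absolute bounds. If $z\in Z$ is not thin and $(g,u)$ is uniformly random in $\Ucal_L$, then $d(z,zu)\le2L$, and
\[
\mathbb P(zu=y)\le AL^{-6}\ \text{ for all } y\in Z,\qquad \mathbb P(zu=y)\ge A^{-1}L^{-6}\ \text{ if } d(z,y)\le L .
\]
\end{lemma}

\begin{proof}
Let $g$ range over a maximal $1$--separated subset of the ball of radius $L$ about $1$. Its size is comparable to $L^6$. Since $|g|_\eps\le\sigma L\le1$, there are models $u_g$ with absolute bounds, say $d(zg,zu_g)\le R_0$ off the thin set. The graph joining points of $Z$ within distance $R_0+1$ is a union of an absolute number of matchings. Let $v$ range over the corresponding involutions and the identity, and take the pairs $(g,u_gv)$. The number of pairs carrying $z$ to $y$ is $O(1)$, and is at least $1$ when $d(z,y)\le L$.
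\end{proof}

\section{Solving the surface relation}\label{Sec:Relation}

Define absolute constants
\[
q=\lceil 9^6A^4\rceil,\qquad n=N_0(q+1).
\]
Let $\Lambda$ be the closed surface group of genus $8n$ generated by the standard side pairings of a regular $32n$--gon centered at $o$. Lift it to $H$, with generators $a_j,b_j$ satisfying $\prod_j[a_j,b_j]=1$. Let $F$ be the free group on these generators. The goal of this section is the following statement.

\begin{proposition}\label{Prop:Action}
For all $\eta,r\in(0,1)$, there is $C=C(\eta,r)$ with the following property. For every $M$ and $\eps$, there are a finite set $\Omega$ with a transitive $F$--action, and a map $p\colon\Omega\to X$, such that:
\begin{enumerate}
\item $|\Omega|\le C\vol_\eps(X)$ and $|p^{-1}(X_r)|\le C\vol_\eps(X_{2r})$.
\item Every point outside $X_r$ is within $d_\eps$--distance $\eta$ of $p(\Omega)$.
\item If $p(\omega)\notin X_r$, then the relator $\prod_j[a_j,b_j]$ fixes $\omega$, and $d_\eps(p(\omega s),p(\omega)s)\le\eta$ for every $s\in\{a_j^{\pm1},b_j^{\pm1}\}$.
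\end{enumerate}
\end{proposition}

We need a standard fact about covers with prescribed boundary; compare \cite{Neumann}.

\begin{lemma}\label{Lem:Wreath}
Let $\ba,\bb$ be permutations of $Z$, and let $\Ccal$ be a finite set. Let $\nu$ be a permutation of $Z\times\Ccal$ that restricts to an even permutation of each fiber $\{z\}\times\Ccal$. Then there are permutations $\tilde\ba,\tilde\bb$ of $Z\times\Ccal$, covering $\ba,\bb$, such that $[\tilde\ba,\tilde\bb]=\nu\cdot([\ba,\bb]\times\mathrm{id})$.
\end{lemma}

\begin{proof}
The pair $\ba,\bb$ defines a cover $Y$ of a one-holed torus, based on the boundary. Every component of $Y$ has positive genus. The permutation $\nu\cdot([\ba,\bb]\times\mathrm{id})$ defines a cover of $\bdy Y$ with fiber $\Ccal$ and even monodromy on each circle. Every even permutation is a commutator \cite{Ore}, so this cover extends over each component of $Y$. Take the monodromy of the composite cover of the torus.
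\end{proof}

Here is the plan for the proof of Proposition~\ref{Prop:Action}.
\begin{enumerate}[1.]
\item Divide the handles into $2n$ blocks of four. Deform each block by conjugating its second and third handles, and compensating in the fourth.
\item Take one copy of $Z$ for each choice of deformations, and let $F$ act on it by models.
\item Show that Lemma~\ref{Lem:Wreath}, applied to the first three handles of a block, inserts one prescribed involution into the relator.
\item Use each half of the blocks to cancel the error made by the other half.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{Prop:Action}]
Block $k$ consists of the handles $4k-3,\dots,4k$. When a block is fixed, we renumber its handles $1,\dots,4$, and write $c_j=[a_j,b_j]$ and $e_k=c_1c_2c_3c_4$. Thus $e_1\cdots e_{2n}=1$.

\begin{claim}\label{Claim:Compensate}
For $g,g'\in G$ close to $1$, there are $a^*,b^*\in G$ within $d_\eps$--distance $O(|g|_\eps+|g'|_\eps)$ of $a_4,b_4$, such that
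\[
c_1\cdot gc_2g^{-1}\cdot g'c_3g'^{-1}\cdot[a^*,b^*]=e_k .
\]
\end{claim}

The commutator map $H^2\to H$ is a submersion at $(a_4,b_4)$, since this pair has finite centralizer. A real analytic local section extends holomorphically to $G$. This defines $(a^*,b^*)$ as a smooth function of $(g,g')$ that carries $H^2$ into $H^2$. Such a function satisfies the stated estimate, uniformly in $\eps$.

\smallskip
Fix models $\ba_j,\bb_j$ of all the generators, taking the model of the very first generator to be a single cycle. Write $\bc_j=[\ba_j,\bb_j]$. For constants $D$ and $L\ll L'$ to be chosen, define the set of \emph{colors}
\[
\Ccal=\{0,\dots,q\}\times\{1,\dots,D\}\times\{\pm\}\times\prod_{k=1}^{2n}\big(\Ucal_L\times\Ucal_{L'}\times\Ucal_{3L}\times\Ucal_{3L'}\big).
\]
Denote the first coordinate by $i$, and the coordinate in the $k$th factor of the last product by $s_k$. A color is \emph{narrow} for block $k$ if $i\equiv k\pmod{q+1}$, and \emph{wide} otherwise. Each color assigns two pairs $(g,u),(g',u')$ to block $k$: the first two entries of $s_k$ if it is narrow, and the last two if it is wide. Choose models $\ba^*,\bb^*$ of the elements in Claim~\ref{Claim:Compensate}, depending only on $k,g,g'$.

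We regard all these models as color-preserving permutations of $Z\times\Ccal$. Provisionally, let the four handles of block $k$ act by
\[
(\ba_1,\bb_1),\qquad u(\ba_2,\bb_2)u^{-1},\qquad u'(\ba_3,\bb_3)u'^{-1},\qquad(\ba^*,\bb^*).
\]
The product of their commutators is
\[
T_k=\bc_1\cdot u\bc_2u^{-1}\cdot u'\bc_3u'^{-1}\cdot[\ba^*,\bb^*].
\]
On each copy of $Z$, the permutation $T_k$ is a model of $e_k$ that depends only on $i$ and $s_k$. Its bounds are \emph{independent of $D,L,L'$}, because $|g|_\eps$ and $|g'|_\eps$ are small once $\sigma$ is small.

\begin{claim}\label{Claim:Insert}
Let $\iota$ be an involution of $Z\times\Ccal$ of displacement at most $R$, supported on points that are not thin and whose colors are narrow for block $k$. Suppose that $\iota$ changes only the coordinates in $Z\times\{1,\dots,D\}$, and does not depend on $s_k$ or on the sign. If $L$ is large in terms of $R$, and $L'$ is large in terms of $L$, then we can replace $\ba_j,\bb_j$ for $j\le3$ by other permutations of $Z\times\Ccal$ covering them, so that $T_k$ becomes $\iota T_k$.
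\end{claim}

Put $p_1=1$, $p_2=\bc_1u$ and $p_3=\bc_1u\bc_2u^{-1}u'$. Let $\pi_j(\omega)$ be the $Z$--coordinate of $\omega p_j$. Replacing each $\bc_j$ by $\nu_j\bc_j$ changes $T_k$ into
\[
(p_1\nu_1p_1^{-1})(p_2\nu_2p_2^{-1})(p_3\nu_3p_3^{-1})\,T_k .
\]
By Lemma~\ref{Lem:Wreath}, it suffices to write $\iota=\kappa_1\kappa_2\kappa_3$, where $\kappa_j$ preserves $\pi_j$. We do this for one sign and copy the result for the other, which makes $\nu_j=p_j^{-1}\kappa_jp_j$ even on every fiber.

For each transposition $(\omega\ \omega')$ of $\iota$, we seek an auxiliary point $\omega''$ of wide color with
\begin{equation}\label{Eq:Auxiliary}
\pi_1(\omega'')=\pi_1(\omega),\qquad\pi_2(\omega'')=\pi_2(\omega'),\qquad\pi_3(\omega'')=\pi_3(\omega).
\end{equation}
If the auxiliary points are distinct, the identities $(\omega\ \omega')=(\omega\ \omega'')(\omega''\ \omega')(\omega\ \omega'')$ give the factorization. So fix a triple $(z,y_2,y_3)$ that occurs on the right of \eqref{Eq:Auxiliary}. We compare the number of transpositions requesting it with the number of points available. Let $m$ be the number of colors with a given sign and a given value of $i$.

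Given $z$ and the color coordinates of $\omega$ other than $s_k$, the $Z$--coordinate $z'$ of $\omega'$ is determined. The condition $z'\bc_1u=y_2$ holds for a fraction at most $AL^{-6}$ of the choices of $u$. Given $u$, the condition $\pi_3(\omega)=y_3$ holds for a fraction at most $AL'^{-6}$ of the choices of $u'$. So there are at most $mA^2(LL')^{-6}$ requests.

For large $L$, the point $y_2$ is within $2L+O(R+1)\le3L$ of $z\bc_1$. For every color, $z\bc_1u\bc_2u^{-1}$ is within $O(L)$ of $z\bc_1\bc_2$. So for large $L'$, it is within $2L'+O(L)\le3L'$ of $y_3$. There are $q$ wide values of $i$. By Lemma~\ref{Lem:Noise}, the number of available points is at least
\[
qm\cdot A^{-1}(3L)^{-6}\cdot A^{-1}(3L')^{-6}\ \ge\ mA^2(LL')^{-6}.
\]
This proves the claim.

\smallskip
Now put $T=T_1\cdots T_n$ and $T'=T_{n+1}\cdots T_{2n}$. Fix a model $E$ of $e_1\cdots e_n$, independent of the color, and define
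\[
\xi=(ET')^{-1},\qquad \xi'=T^{-1}E,\qquad\text{so that}\qquad \xi\,T\,\xi'\,T'=1 .
\]
On each copy of $Z$, both $\xi$ and $\xi'$ are models of $1$, with bounds independent of $D,L,L'$. Furthermore, $\xi$ does not depend on $s_1,\dots,s_n$, and $\xi'$ does not depend on $s_{n+1},\dots,s_{2n}$.

Apply Lemma~\ref{Lem:Involutions} to $\xi$, for each value of the coordinates on which it depends. This fixes $D$. Split each of the $N_0$ involutions into $q+1$ commuting factors, according to the value of $i$. Off the thin set we obtain $\xi=\iota_1\cdots\iota_n$, where $\iota_k$ is supported on colors narrow for block $k$. We delete all transpositions involving thin points, which only enlarges the thin set. Put
\[
\iota_k'=(T_1\cdots T_{k-1})^{-1}\,\iota_k\,(T_1\cdots T_{k-1}).
\]
This involution does not depend on $s_k$, and its displacement has a bound $R$ independent of $L,L'$. We now choose $L$ and $L'$, and apply Claim~\ref{Claim:Insert} to $\iota_k'$ in block $k$. The product over the first $n$ blocks becomes
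\[
(\iota_1'T_1)\cdots(\iota_n'T_n)=\iota_1\cdots\iota_n\,T .
\]
Treat $\xi'$ and the last $n$ blocks in the same way, with the same constants. In the resulting $F$--action, the relator agrees with $\xi T\xi'T'=1$ off the thin set.

Let $p$ be the position of the $Z$--coordinate. Off the thin set, $d(p(\omega s),p(\omega)s)=O(L')$ for each generator or inverse generator $s$, by Lemma~\ref{Lem:Noise} and Claim~\ref{Claim:Compensate}. All the constants $D,L,L'$ are absolute, as is the bound on $|\Ccal|$. Choose $r_0$ so that the final thin set lies in $X_r$. Then choose $\sigma$ so small that these errors are at most $\eta$ in the metric $d_\eps=\sigma d$. The first generator covers a single cycle on $Z$, so every $F$--orbit maps onto $Z$. Let $\Omega$ be one orbit. Then (3) holds, and (1) and (2) follow from Lemma~\ref{Lem:Cells}.
\end{proof}

\section{From permutations to surfaces}\label{Sec:Surfaces}

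Let $\Omega$ be as in Proposition~\ref{Prop:Action}, with $\eta$ small compared to $r$. Take one copy of the fundamental polygon of $\Lambda$ for each $\omega\in\Omega$, and glue tile $\omega$ to tile $\omega s$ along the side corresponding to $s$. This gives a closed, connected surface $\Sigma$, which covers $\HH^2/\Lambda$ with branching only at vertices. Call a tile \emph{bad} if $p(\omega)\in X_r$, and let $b$ be the number of bad tiles.

For a compact surface $N$ with polygonal boundary, let $\ell(N)$ be the length of $\bdy N$ plus its number of corners. The cutting argument in the next proof is adapted from Lazarovich, Levit and Minsky \cite{LLM}.

\begin{proposition}\label{Prop:Pieces}
By deleting the bad tiles and cutting along geodesic arcs, we obtain from $\Sigma$ a compact convex surface $N$ with $\ell(N)=O(b\log(2|\Omega|))$. If $b=0$ then $N=\Sigma$, and otherwise every component of $N$ has boundary. The surface $N$ has an $(O(\eta),\eps)$--framing. For each tile $\omega$ that is not bad, $p(\omega)=\Gamma\phi(ko)k$ for some $k\in H$ such that $ko$ is a lift of the center of the tile.
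\end{proposition}

\begin{proof}
Let $W$ be the set of vertices of bad tiles. A vertex of cone angle $2\pi j$ corresponds to a $j$--cycle of the relator. If $j>1$, all the tiles in this cycle are bad. So $W$ contains every branch point, and the total angle at $W$ is $O(b)$.

The universal cover of $\Sigma$ is CAT($-1$), and its vertices are uniformly separated. Let $v$ be a point of the preimage $\widetilde W$ of $W$. By comparison, there is an absolute $\theta>0$ such that $d(x,v')\le d(x,v)$ implies $\angle_v(x,v')\le\pi/2-2\theta$, for every $v'\in\widetilde W\smallsetminus\{v\}$. The open Dirichlet cell of $v$ with respect to $\widetilde W$ embeds in $\Sigma$. Hence it contains no sector at $v$ of angle $\theta/2$ and radius $t=\log\area(\Sigma)+O(1)$. It follows that, for each such sector, some geodesic of length at most $2t$ runs from $v$ to $\widetilde W$, starting within angle $\pi/2-2\theta$ of the sector.

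Cover the directions at $W$ by $O(b)$ such sectors. The initial directions of the resulting arcs leave no gap of angle $\pi$. Start with the graph formed by the edges of the bad tiles, and add the arcs one at a time. Omit an arc if its initial direction is already present, and otherwise stop it when it first returns to the graph drawn so far. The final graph has $O(b)$ edges, length $O(bt)$, and complementary angles at most $\pi$. Cutting along it and deleting the bad tiles gives $N$.

Develop the universal cover of a component of $N$ into $\HH^2$. On the part lying in the translate of the polygon by $\lambda\in\Lambda$, with label $\omega$, set $\phi=\tilde p\lambda^{-1}$, where $\tilde p\in G$ is a lift of $p(\omega)$. Choose one lift freely. On crossing the side $s$, choose the unique lift of $p(\omega s)$ within $\eta$ of $\tilde ps$. Going around an interior vertex returns to the same lift, since the accumulated error is $O(\eta)<r$. So $\phi$ is well defined, and is equivariant under a homomorphism to $\Gamma$. A segment of length $1$ crosses $O(1)$ tiles, so $\phi$ is an $(O(\eta),\eps)$--framing.
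\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Closed}]
Choose $r$, in terms of the injectivity radius, so that $X_r$ is empty. Take $\eta$ small and $\eps=c_0\delta$. Propositions~\ref{Prop:Action} and~\ref{Prop:Pieces} give a closed, connected surface of area at most $C\vol(M)\delta^{-3}$, with an $(O(\eta),\eps)$--framing. By Lemma~\ref{Lem:Smooth}, it immerses in $M$ with principal curvatures $O(\eta\eps)$. Hence it is $(1+\delta)$--QF. It is $\delta$--ubiquitous by Proposition~\ref{Prop:Action}(2) and Lemma~\ref{Lem:Criterion}.
\end{proof}

\section{Closing up in a cusped manifold}\label{Sec:Cusps}

In this section, $M$ has cusps. We first show that a framed surface whose boundary has bounded height can be closed up at linear cost. We then enlarge the surface of Proposition~\ref{Prop:Pieces} until its boundary has bounded height. These two steps are modeled on the hamster wheels and the umbrellas of \cite{KW}, respectively.

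\subsection{Closing up at linear cost}
We use the construction of Kahn and Wright in the following form.

\begin{theorem}[Kahn--Wright \cite{KW}]\label{Thm:KW}
For every $\eta>0$ there is $\eta'>0$ such that the following holds for all large integers $R$. Suppose that $x\in G$ and $\gamma\in\Gamma$ satisfy $d_1(xh_{2R},\gamma x)\le\eta'$, and that $xh_to$ has height at most $2\log R$ for $0\le t\le2R$. Then there is a closed surface $\HH^2/\Delta$ with an $\eta$--framing $(\rho,\phi)$, such that $h_{2R}\in\Delta$ represents a simple closed geodesic, $\rho(h_{2R})=\gamma$, and
\[
d_1\big(\phi(h_to)h_t,\ xh_t\big)\le\eta\qquad\text{for } 0\le t\le2R .
\]
\end{theorem}

This is a restatement of what is proved in \cite{KW}, rather than one of its numbered theorems, so we give the translation. By the closing lemma, $\gamma$ is a good curve, and it lies below the cutoff height. The feet of good pants are equidistributed along $\gamma$ \cite[Section 3]{KW}, so one of them is close to the normal direction given by $x$. Every good pair of pants with a cuff below the cutoff height occurs in a closed good assembly \cite[Section 5]{KW}; see also the summaries in \cite{HRW, Sun}. By \cite[Section 2 and Appendix]{KW}, the assembly has a perfect model $\HH^2/\Delta$, with cuffs of length $2R$, and a map $e$ from frames along the model cuffs to frames along the actual cuffs. The map $e$ is affine along each cuff, respects feet up to a small error, and preserves slow and constant turning normal fields. It has small distortion up to any fixed distance, meaning that $e(k)^{-1}e(k')$ is close to $k^{-1}k'$. The framing is $\phi(y)=e(k)k^{-1}$, where $k\in H$ is the frame along a cuff at the point nearest to $y$.

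For a convex surface $N$, let $N^+$ denote its $1$--neighborhood in the complete surface containing it.

\begin{proposition}\label{Prop:Close}
For every $\eta_1>0$ there is $\eta>0$ with the following property. Let $N$ be a compact convex surface with an $\eta$--framing. Suppose that every component has boundary, and that $\bdy N$ has height at most $h$. Then $N$ embeds isometrically in a closed, connected, oriented hyperbolic surface $S$, with an $\eta_1$--framing extending that of $N$, such that
\[
\area(S)\le C(M,\eta_1,h)\area(N^+).
\]
\end{proposition}

\begin{proof}
In this proof, the constants in $O(\eta)$ depend only on $M$. We freely replace a surface by its $1$--neighborhood, using Lemma~\ref{Lem:Smooth}. The boundary then has curvature between $\tanh1$ and $\coth1$. The lengths of its components are bounded below, because closed geodesics of the surface map to loxodromic elements of comparable length.

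\smallskip\noindent\emph{Bands.}
The frames whose $h_t$--orbit rises above height $\log T$ during time $T$ have Haar measure $O(1/T)$. The frame flow is mixing. So for all large $T$, any two frames in a given compact set are joined, up to errors $\eta$ at the ends, by an orbit segment of length $T$ and height at most $\log T$.

Given two outward unit normals to $\bdy N$, delete from the complete surface the half-planes orthogonal to them at distance $T/2$. Glue the two resulting lines so that the normals join up to a geodesic arc of length $T$. Define $\phi$ to be constant along each lift of this arc, using an orbit segment as above. We call this \emph{attaching a band}. Any number of bands can be attached at once, provided that their feet are uniformly separated. The union of $N$ and the arcs is uniformly quasiconvex. Hence the framing extends to its convex hull, by nearest points, as an $O(\eta)$--framing.

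Join the components of $N$ in a row by bands of a fixed length, and pass to the $1$--neighborhood of the convex hull. The area of $N^+$ grows by a bounded factor, and the height of the boundary stays bounded. So we may assume that $N$ is connected.

\smallskip\noindent\emph{Boundary curves of length $2R$.}
Fix a small $s>0$ depending on $M$, and let $R$ be a large integer. Mark points on $\bdy N$ with spacing between $s$ and $2s$. For each, take the line orthogonal to the outward normal at distance $R/2$. Consecutive lines are at distance $R+O(1)$. Between two consecutive lines, on the side away from $N$, insert the line at distance exactly $R$ from both; it is determined by a right-angled hexagon. The inserted lines are at distance $R/2+O(1)$ from $N$, and the feet on $\bdy N$ of all the lines are uniformly separated.

Delete the half-planes beyond all these lines, and double. The second copy of $N$ is its \emph{mirror image}, which we frame by $\bar\phi(m_\pi y)=\phi(y)m_\pi^{-1}$. The double is obtained by attaching bands between the two copies, so it has an $O(\eta)$--framing. Its convex core $Y$ contains $N$, since $s$ is small. Each component of $\bdy Y$ is the double of a common perpendicular of consecutive lines, and so has length $2R$. Both $\area(Y)$ and the number of these components are at most a constant times $\area(N^+)$.

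Normalize a component of $\bdy Y$ to be the axis of $h_{2R}$, and put $\gamma=\rho(h_{2R})$. This curve follows two bands, apart from arcs of bounded length. So on $[0,2R]$, the path $t\mapsto\phi(h_to)h_t$ is $O(\eta)$--close to a pseudo-orbit with $O(1)$ jumps of size $O(\eta)$. It is therefore $O(\eta)$--shadowed by an orbit $xh_t$. This orbit has height at most $2\log R$, and $d_1(xh_{2R},\gamma x)=O(\eta)$.

\smallskip\noindent\emph{Filling the boundary curves.}
We use a version of the doubling trick of \cite{KM}. Let $\eta_2$ be a small multiple of $\eta_1$, and take $\eta$ small compared to $\eta_2$ and to the corresponding $\eta'$. Since $m_\theta$ commutes with $h_t$ and preserves $d_1$, Theorem~\ref{Thm:KW} applies to every pair $(xm_\theta,\gamma)$. Let $\theta$ run from $0$ to $\pi$ in $\lceil1/\eta_2\rceil$ equal steps. We obtain closed surfaces $S_\theta$ with $\eta_2$--framings. By subgroup separability \cite{Scott}, we may pass to finite covers in which the distinguished geodesic lifts, is non-separating, and has a collar of width $1$.

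Cut each $S_\theta$ along this geodesic, and glue the pieces end to end in order of $\theta$. Glue the first free boundary to $Y$. The last free boundary lies on the same side of the axis as $Y$, with frames close to $xm_\pi h_t$. So it can be glued to the corresponding boundary curve of a mirror image of $Y$. Do this for every component of $\bdy Y$, using the same mirror image each time. The result is a closed, connected, oriented surface $S$. Across each seam, the holonomies agree and the framings differ by $O(\eta_2)$. A geodesic segment of length $1$ crosses at most two seams. Hence $S$ has an $\eta_1$--framing.

Finally, $R$ is fixed, so the pairs $(x,\gamma)$ range over a compact set modulo $\Gamma$. After moving $x$ by at most $\eta e^{-2R}$, we need only finitely many of them. Thus each component of $\bdy Y$ contributes bounded area.
\end{proof}

\subsection{Moving the boundary out of the cusps}

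\begin{lemma}\label{Lem:Umbrella}
Let $N$ be a compact convex surface with an $(\eta,\eps)$--framing, whose components all have non-empty polygonal boundary. Suppose that $N$ has height at most $w+h$. Then $N$ lies in a compact convex surface $N'$ with an $O(\eta)$--framing extending that of $N$, such that:
\begin{enumerate}
\item In the universal cover, $N'$ contains the ball of radius $w+2$ about each point of $N$ of height zero, and the framing is an $(O(\eta),\eps)$--framing on this ball.
\item Every component of $N'$ has boundary, and $\bdy N'$ has height $O(1)$.
\item $\area(N'^+)\le\area(N)+C(\eta,h)\,\ell(N)\,e^{1.03w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat one component $\widetilde N/\Delta$. Extend the framing to $\HH^2$, and let $f$ be as in Lemma~\ref{Lem:Smooth}. Let $N_1$ be the convex hull of the $1$--neighborhood of $\widetilde N$ and the balls in (1). It lies within $O(1)$ of their union. So it lies within $w+O(1)$ of $\widetilde N$, and has height at most $1.01w+h+O(1)$. Let $\Bcal$ be the set of horoballs that meet $f(\bdy N_1)$. For $B\in\Bcal$, let $t_B$ be the greatest depth of $f(N_1)$ in $B$.

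\begin{claim}\label{Claim:Bend}
The framing can be changed outside $N_1$ to an $O(\eta)$--framing whose map $f'$ agrees with $f$ on $N_1$, and has depth at most $t_B+\log(1/\eta)+O(1)$ in every $B\in\Bcal$.
\end{claim}

Suppose that some $f(y^*)$ has depth $t_B+D_0+\log(1/\eta)$ in $B$. Choose $y\in N_1$ of depth $t_B$, and let $y_B$ be the first point of $[y,y^*]$ of depth $t_B+D_0$. The image of this segment rises by a further $\log(1/\eta)$. So at $f(y_B)$, its direction is within $O(\eta)$ of the direction of the center of $B$. It follows that $d(y,y_B)\le2D_0$, while $d(N_1,y_B)\ge D_0/2$. Let $H_B$ be the half-plane beyond $y_B$ whose boundary is orthogonal to the segment at $y_B$. We make these choices equivariantly; the stabilizer of $B$ in $\Delta$ is trivial, as $\rho(\Delta)$ has no parabolics.

By thinness of triangles, every geodesic from $N_1$ to the $2$--neighborhood of $H_B$ passes within $O(1)$ of $y_B$. If two of these neighborhoods met, a shortest path from $N_1$ to a common point would give $d(y_B,y_{B'})\le2D_0+O(1)$. This contradicts the separation of the horoballs, so the neighborhoods are disjoint.

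On $H_B$, multiply $\phi$ on the left by the rotation through an angle $\theta$ about the geodesic joining the endpoints of $f(\bdy H_B)$. Here $\theta$ is a large absolute multiple of $\eta$. The result is an $O(\eta)$--framing. Seen from $f(y_B)$, the ideal boundary of $f(H_B)$ is $O(\eta)$--close to half of a great circle, and the center of $B$ is $O(\eta)$--close to its midpoint. After the rotation, this arc misses the center of $B$ by at least $\eta$. The rest of the ideal boundary of $f'(\HH^2)$ is far from that center. Since $f'(\HH^2)$ is close to the convex hull of its ideal boundary, the depth bound follows.

Now let $B\in\Bcal$ be a horoball for which no $y^*$ exists. Then $f'^{-1}(B)$ is uniformly quasiconvex and meets $N_1$, but stays far from every $y_{B'}$. So it misses the $2$--neighborhood of every $H_{B'}$, and $f'=f$ on it. This proves the claim.

\smallskip
Let $\widetilde N'$ be the convex hull of $N_1$ and the sets $f'^{-1}(B)$ for $B\in\Bcal$. By quasiconvexity, it lies within $O(1)$ of their union. A point of $\bdy\widetilde N'$ cannot map to the interior of a horoball in $\Bcal$. It lies within $O(1)$ of $\bdy N_1\cup\bigcup_{\Bcal}f'^{-1}(B)$, whose image misses all the other horoballs. This proves (1) and (2).

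In the rest of the proof, constants may depend on $\eta$ and $h$. A geodesic segment of length $2t$ in a horoball reaches depth $t-O(1)$. So by Claim~\ref{Claim:Bend}, $f'^{-1}(B)$ lies in a disk of radius $1.01t_B+O(1)$. Let $d_B$ be the distance from $f^{-1}(B)$ to $\widetilde N$. Then
\[
t_B\le1.01(w-d_B)+O(1).
\]
For $d_B=0$ this is the height bound on $N_1$. For $d_B>0$ it holds because $N_1$ lies within $w+O(1)$ of $\widetilde N$.

The quasiconvex set $f^{-1}(B)$ contains a point outside $\widetilde N$, so it comes within $d_B+O(1)$ of $\bdy\widetilde N$. A unit disk meets $O(1)$ of these sets. Hence, modulo $\Delta$, there are $O(\ell(N)e^j)$ horoballs in $\Bcal$ with $j\le d_B<j+1$. The area of $N'^+\smallsetminus N$ is therefore at most a constant times
\[
\ell(N)\,e^w+\sum_{j\ge0}\ell(N)\,e^j\,e^{(1.01)^2(w-j)}=O\big(\ell(N)\,e^{1.03w}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
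If $M$ is closed, apply Theorem~\ref{Thm:Closed} with $\min\{\delta,K-1\}$ in place of $\delta$. So suppose that $M$ has cusps. Choose $\eta_1$ so small that every closed surface with an $\eta_1$--framing is $K$--QF. Choose $r$ so small that Lemma~\ref{Lem:Thin} applies to $2r$, and so that, for every $\eps$, no frame over the $2$--neighborhood of $M_0$ lies in $X_r$. Then choose $\eta$ sufficiently small in terms of $M,r,\eta_1$. Put $\eps=c_0\delta$. The constants below are independent of $\eps$.

Propositions~\ref{Prop:Action} and~\ref{Prop:Pieces} give a framed convex surface $N$. Every frame over the $1$--neighborhood of $M_0$ is within $d_\eps$--distance $\eta$ of the frame at a tile center of height zero. If $N$ is closed, put $S=N$. Otherwise, Lemma~\ref{Lem:Thin} shows that $N$ has height at most $w+O(1)$, and that
\[
\area(N)=O(\eps^{-3}),\qquad\ell(N)=O\big(\eps^{-1}\log^3(2/\eps)\big).
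\]
Since $e^{1.03w}\le\eps^{-1.2}$, Lemma~\ref{Lem:Umbrella} gives a surface $N'$ with $\area(N'^+)=O(\eps^{-3})$. Proposition~\ref{Prop:Close} embeds it in a closed, connected surface $S$ with an $\eta_1$--framing.

In either case, $S$ is $K$--QF and has genus $O(\delta^{-3})$. By Lemma~\ref{Lem:Umbrella}(1), it satisfies the hypothesis of Lemma~\ref{Lem:Criterion}. Hence it is $\delta$--ubiquitous over $M_0$.
\end{proof}

\section{The lower bound}\label{Sec:Lower}

\begin{proof}[Proof of Theorem~\ref{Thm:Lower}]
For $x\in G$, consider the segment of length $\delta$ orthogonal to $x\HH^2$ with midpoint $xo$. Let $\Pi_x,\Pi_x'$ be the planes orthogonal to it at its endpoints. Let $Q<\Gamma$ be a QF group of genus $g$, and let $E_Q\subset G$ be the set of $x$ for which the limit set of $Q$ is essential in the closed annulus between $\bdy\Pi_x$ and $\bdy\Pi_x'$. Let $Y$ be a boundary component of the convex hull of the limit set, or the hull itself if $Q$ is Fuchsian. Then $\area(Y/Q)=4\pi(g-1)$.

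If $x\in E_Q$, then $Y$ meets every path from $\Pi_x$ to $\Pi_x'$. Hence the orthogonal projection of $Y\cap B(xo,2)$ to $x\HH^2$ covers the disk of radius $1/2$ about $xo$. This projection is $1$--Lipschitz, so $\area(Y\cap B(xo,2))\ge1/2$.

Now fix $y\in Y$, and suppose that $x\in E_Q$ and $d(xo,y)\le2$. Seen from $y$, the circle $x\,\bdy\HH^2$ is within Hausdorff distance $O(\delta)$ of the limit set. All these circles therefore lie in a ball of radius $O(\delta)$ in the $3$--dimensional space of circles. So the set of such $x$ has Haar measure $O(\delta^3)$. By Fubini's theorem,
\[
\tfrac12\vol_1(Q\backslash E_Q)\le\int_{Y/Q}\vol_1\{x\in E_Q: d(xo,y)\le2\}\,dy=O(g\,\delta^3).
\]
As $Q$ ranges over a collection that is $\delta$--ubiquitous over $M_0$, the images of the sets $E_Q$ in $X$ cover all frames over $M_0$. Summing the last inequality completes the proof.
\end{proof}

\end{document}
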